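\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\hK}{\widehat K}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\maze}{maze}
\DeclareMathOperator{\ev}{ev}

\title{Positive simplicial volume without free subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every dimension at least~$4$ we construct closed manifolds of positive simplicial volume whose fundamental groups are torsion-free and contain no non-abelian free subgroup. Their simplicial volumes are dense in~$\R_{\geq0}$. We also obtain a torsion-free finitely presented group without non-abelian free subgroups on which stable commutator length does not vanish. The main tool is a Higman embedding theorem that creates no free subgroups and along which bounded cohomology classes extend.
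\end{abstract}

\section{Introduction}

Gromov's simplicial volume~$\|M\|$ of an oriented closed connected manifold~$M$ is the infimum of the $l^1$-norms of its real fundamental cycles. It is zero if $\pi_1(M)$ is amenable, and it is positive for negatively curved manifolds and for locally symmetric manifolds of non-compact type~\cite{Gro,LS}. In these positive examples, $\pi_1(M)$ contains the free group~$F_2$. In dimensions $2$ and~$3$ this holds for \emph{all} manifolds of positive simplicial volume, by the classification of surfaces and by geometrisation~\cite{Som}.

This raises the von Neumann--Day problem for simplicial volume: does $\|M\|>0$ force $\pi_1(M)$ to contain~$F_2$? To our knowledge, this has remained open in every dimension above~$3$.

We say that a group has \emph{no free subgroups} if it does not contain~$F_2$. Non-amenable groups of this kind were found by Ol'shanskii~\cite{Ol80}, and finitely presented ones by Ol'shanskii and Sapir~\cite{OS} and by Lodha and Moore~\cite{LM}. For the finitely presented examples, however, the known results are vanishing theorems. Stable commutator length vanishes on groups that satisfy a law, such as those of Ol'shanskii and Sapir~\cite{Cal10}, and on groups of orientation-preserving piecewise linear homeomorphisms of the interval~\cite{Cal07}. The Lodha--Moore group has trivial second real bounded cohomology~\cite{FL}, and Thompson's group~$F$ is boundedly acyclic~\cite{Mon}.

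We show that the answer is negative in all dimensions above~$3$.

\begin{theorem}[no free subgroups; Section~\ref{subsec:A}]\label{thm:A}
Let $d\geq4$. There is an oriented closed connected smooth $d$-manifold~$M$ with $\|M\|>0$ such that $\pi_1(M)$ is torsion-free and has no free subgroups. The simplicial volumes of such $d$-manifolds are dense in~$\R_{\geq0}$.
\end{theorem}

The corresponding statement for stable commutator length holds as well.

\begin{theorem}[stable commutator length; Section~\ref{subsec:B}]\label{thm:B}
There is a torsion-free finitely presented group~$G$ with no free subgroups that contains an element $g\in[G,G]$ with $\scl_G g>0$.
\end{theorem}

\subsection*{Method}

We first solve the problem for recursively presented groups. Free subgroups of a hyperbolic group can be destroyed by iterated small cancellation~\cite{Ol93}. This process may kill stable commutator length~\cite{CFH}. We show that it can also be carried out, effectively, with almost no loss of $l^1$-semi-norm.

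\begin{theorem}[controlled quotients; Section~\ref{sec:sc}]\label{thm:C}
Let $\Gamma$ be a torsion-free hyperbolic group, let $n\geq2$ and let $\epsilon>0$. There is an epimorphism $\pi\colon\Gamma\to Q$ onto a torsion-free recursively presented group with no free subgroups such that
\[ \|\pi_*\alpha\|_1\geq(1-\epsilon)\cdot\|\alpha\|_1 \]
for all $\alpha\in H_k(\Gamma;\R)$ with $2\leq k\leq n$. Moreover, $H_2(\Gamma;\Z)\to H_2(Q;\Z)$ is injective and has torsion-free cokernel.
\end{theorem}

The main difficulty is to pass to a finite presentation. Higman's construction~\cite{Hig} introduces free subgroups and gives no control over bounded cohomology. We replace it by the following result. A group~$K$ is \emph{superperfect} if $H_1(K;\Z)=H_2(K;\Z)=0$.

\begin{theorem}[controlled embeddings; Section~\ref{sec:emb}]\label{thm:D}
Let $K$ be a finitely generated, recursively presented, superperfect group and let $\epsilon>0$. There is a finitely presented group $G=N\rtimes\Lambda$ with $K\leq N$ such that:
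\begin{enumerate}
\item $\Lambda$ is torsion-free and solvable, and $N$ is a directed union of finite direct powers of~$K$.
\item Every class $\beta\in H^k_b(K;\R)$ extends to a class on~$G$ of norm at most $(1+\epsilon)\cdot\|\beta\|_\infty$, and every homogeneous quasimorphism on~$K$ extends to one on~$G$.
\end{enumerate}
\end{theorem}

The idea is to place a copy of a finitely presented cover of~$K$ at each vertex of a labelled subgraph of the square grid. Adjacent copies are identified by conjugation with the edge label. The graph has large holes whose boundaries spell the relators of~$K$, so walking around a hole makes the corresponding relator central. Finitely many local rules enforce this pattern. The graph has density close to~$1$, so bounded cocycles can be averaged over it.

Finally, we turn homology classes into manifolds by cross-products and normed Thom realisation, as in the work of Heuer and L\"oh~\cite[Section~8]{HL}.

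\subsection*{Organisation of this article}

Section~\ref{sec:prelim} collects standard facts, and Section~\ref{sec:sc} proves Theorem~\ref{thm:C}. The labelled graphs are built in Section~\ref{sec:mazes} and the group~$\Lambda$ in Section~\ref{sec:bool}. These are combined in Section~\ref{sec:emb} to give Theorem~\ref{thm:D}. Theorems~\ref{thm:A} and~\ref{thm:B} are deduced in Section~\ref{sec:mfd}.

\section{Simplicial volume and bounded cohomology}\label{sec:prelim}

The class of groups with no free subgroups is closed under quotients, extensions and directed unions. We use the following facts about the $l^1$-semi-norm on group homology~\cite{Gro,Fri}.

\begin{prop}\label{prop:basic}\leavevmode
\begin{enumerate}
\item Homomorphisms do not increase $\|\cdot\|_1$, and $\|\alpha\|_1$ is the supremum of $\langle\beta,\alpha\rangle$ over all bounded classes~$\beta$ with $\|\beta\|_\infty\leq1$.
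\item Epimorphisms with amenable kernel induce isometric isomorphisms in real bounded cohomology.
\item Classes of degrees $k$ and~$l$ satisfy
$\|\alpha\|_1\|\alpha'\|_1\leq\|\alpha\times\alpha'\|_1\leq\binom{k+l}{k}\|\alpha\|_1\|\alpha'\|_1$.
\item Let $\Gamma$ act on a non-empty set~$P$ with amenable stabilisers, and let $C_*(P)$ be the oriented chain complex of the full simplex on~$P$. An orbit map induces a norm-preserving map $H_k(\Gamma;\R)\to H_k(C_*(P)_\Gamma\otimes\R)$.
\end{enumerate}
\end{prop}

The last item is dual to the fact that invariant bounded alternating cochains on~$P$ compute $H^*_b(\Gamma;\R)$ isometrically~\cite[Chapter~4]{Fri}.

\begin{thm}[normed Thom realisation \cite{Tho,CL}, {\cite[proof of Theorem~8.1]{HL}}]\label{thm:thom}
For $d\geq4$ there is an integer $c_d>0$ with the following property. If $G$ is finitely presented and $\alpha\in H_d(G;\R)$ is integral, then there is an oriented closed connected smooth $d$-manifold~$M$ with $\pi_1(M)\cong G$ and $\|M\|=c_d\cdot\|\alpha\|_1$.
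\end{thm}

Indeed, $c_d\cdot\alpha$ is represented by a manifold, surgery makes the map to~$BG$ a $\pi_1$-isomorphism, and then Gromov's mapping theorem applies.

\section{Small cancellation quotients: Proof of Theorem~\ref{thm:C}}\label{sec:sc}

\subsection{Small words}

Let $\Gamma$ be a non-elementary torsion-free hyperbolic group. Fix a Cayley graph with $\delta$-slim triangles, where $\delta\in\N_{>0}$. For a word~$w$, let $\gamma_w$ be the bi-infinite path through~$1$ that reads the powers of~$w$.

\begin{defn}
Let $0<\lambda\leq1$. A word~$w$ is \emph{$\lambda$-small} if all its cyclic permutations are geodesic and there is an integer~$\Delta$ with $100\delta\leq\Delta\leq\lambda|w|$ such that the following holds. If $g\in\Gamma$ and two vertices $p,q$ of~$\gamma_w$ with $\Delta\leq d(p,q)\leq2\Delta$ both lie within~$10\delta$ of~$g\gamma_w$, then $g\in\langle w\rangle$.
\end{defn}

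Here $\gamma_w$ is a $100\delta$-local geodesic. So it is a $(2,2\delta)$-quasi-geodesic, and its subpaths lie within Hausdorff distance~$3\delta$ of geodesics~\cite[III.H.1.13]{BH}. Up to powers of~$w$ there are only finitely many triples $(g,p,q)$ to inspect. Hence smallness is decidable for rational~$\lambda$.

\begin{lemma}\label{lem:small}
If $x,y\in\Gamma$ do not commute, then for every~$\lambda$ some element of~$\langle x,y\rangle$ is conjugate to a $\lambda$-small word.
\end{lemma}
\begin{proof}
The group $\langle x,y\rangle$ contains a free group~$H$ of rank~$2$ that is malnormal and quasi-convex in~$\Gamma$~\cite{Kap}. Choose cyclically reduced words~$u_m$ in a basis of~$H$ that are not proper powers, satisfy $C'(1/m)$, and have lengths tending to infinity. Let $w_m$ be a shortest word in the conjugacy class of~$u_m$ in~$\Gamma$. Then $|w_m|$ and $|u_m|$ are comparable. After a translation, $\gamma_{w_m}$ is at uniformly bounded distance from the axis~$A_m$ of~$u_m$ in the Cayley tree of~$H$.

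Put $\Delta=\lfloor\lambda|w_m|\rfloor$ and let $m$ be large. Suppose that $A_m$ and $gA_m$ are boundedly close at two points about~$\Delta$ or more apart. Malnormality and quasi-convexity give $g\in H$. In the tree, the two axes then share a segment whose length is a fixed positive proportion of~$|u_m|$. By $C'(1/m)$ we get $g\in\langle u_m\rangle$. So $w_m$ is $\lambda$-small.
\end{proof}

We use the small cancellation theorem of Delzant, Gromov and Coulon~\cite{DG,Co14} in the following form. See \cite[Theorem~4.12]{CSW} for a summary and \cite[Proposition~5.18]{Co16} for torsion-freeness.

\begin{thm}\label{thm:sc}
There are universal constants $\delta_1,\rho_0\geq1$ with the following property. Let $\rho\geq\rho_0$ and let $w$ be $3^{-\rho}$-small. Then $\bar\Gamma=\Gamma/\ncl w$ is torsion-free hyperbolic. Moreover, $\Gamma$ acts isometrically on a length space~$\dot X$, with a base point~$o$ and an orbit $P=\Gamma v$ of \emph{apices}, such that:
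\begin{enumerate}
\item The space $\bar X=\dot X/\ncl w$ is geodesic and $\delta_1$-hyperbolic, and $\bar\Gamma$ acts on it properly and cocompactly.
\item The stabiliser of~$v$ is the malnormal subgroup~$\langle w\rangle$, and distinct apices are at least $2\rho$ apart. We have $d(o,v)=d(o,P)=\rho$, and $d(o,go)\leq1$ if $|g|\leq100\delta$.
\item Non-trivial elements of~$\ncl w$ move each $x\in\dot X$ by at least $\min\{2d(x,P),\rho/5\}$.
\end{enumerate}
\end{thm}

To obtain~$\dot X$, rescale the Cayley graph by $c/\Delta$ for a small universal~$c$, and attach hyperbolic cones of radius~$\rho$ along the translates of the cylinder of~$w$. Before rescaling, smallness bounds the overlaps of the cylinders by a universal multiple of~$\Delta$. After rescaling, $w$ has translation length at least $c\cdot3^\rho/2\geq10\pi\sinh\rho$. So the hypotheses of the cited theorem hold. We take $\delta_1$ large enough for both thin triangles and the four-point inequality for Gromov products~$(a|b)_y$.

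\subsection{The $l^1$-semi-norm of one quotient}

\begin{prop}\label{prop:step}
For $n\geq2$ there is a constant~$C$, depending only on~$n$, with the following property. Let $\rho\geq C$, let $w$ be $3^{-\rho}$-small, and let $\pi\colon\Gamma\to\bar\Gamma$ be the projection. Then
\[ \|\alpha\|_1\leq(1+C/\rho)\cdot\|\pi_*\alpha\|_1\qquad\text{for all $\alpha\in H_k(\Gamma;\R)$, $2\leq k\leq n$,} \]
and $H_2(\Gamma;\Z)\to H_2(\bar\Gamma;\Z)$ is injective with torsion-free cokernel.
\end{prop}

\begin{proof}
Let $\bar P\subset\bar X$ be the image of~$P$. The torsion-free group~$\bar\Gamma$ acts freely on~$\bar P$, and hence on the simplices spanned by~$\bar P$. We will cut these simplices into pieces that lift to~$P$. Throughout, $\rho$ is large in terms of $n$ and~$\delta_1$.

\smallskip\noindent\emph{Step 1: standard paths.}
For $y\in\bar P$ and $a,b\in\bar P\setminus\{y\}$ put
\[ D_y(a,b)=\delta_1+\max\{0,\ \rho/2-(a|b)_y\}. \]
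These functions are symmetric. They satisfy $D_y(a,a)=\delta_1$ and $D_y(a,c)\leq\max\{D_y(a,b),D_y(b,c)\}+\delta_1$, which implies the triangle inequality. If $D_y(a,b)>\delta_1$, then $(y|b)_a=d(a,y)-(a|b)_y>\rho$, and so $D_a(y,b)=\delta_1$. For given $a,b$, properness leaves only finitely many such~$y$.

These are the projection axioms. Bestvina, Bromberg, Fujiwara and Sisto~\cite[Theorem~4.1]{BBFS} construct from them functions~$d_y$ with $|d_y-D_y|\leq2\delta_1$. The construction is canonical, and hence $\bar\Gamma$-invariant. The $d_y$ are symmetric and satisfy the triangle inequality, and with $\theta=11\delta_1$ we have
\begin{equation}\label{eq:strong}
d_y(a,b)>\theta\quad\Longrightarrow\quad d_b(a,c)=d_b(y,c)\ \text{ for all }c\neq b.
\end{equation}
For $t\geq2\theta$, the points~$y$ with $d_y(a,b)>t$ are totally ordered, and they are the interior vertices of the \emph{standard path}~$[a,b]_t$. Subpaths of standard paths are standard. If $y_0<y_1<y_2$ lie on~$[a,b]_t$, then $d_{y_1}(y_0,y_2)=d_{y_1}(a,b)$ \cite[Section~2]{BBFS}. We consider $t\in I=[3\theta,\rho/8]$.

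\begin{claim}\label{claim:tri}
For distinct $a,b,c\in\bar P$, the $1$-cycle $[a,b]_t+[b,c]_t+[c,a]_t$ has norm at most~$9$. Its norm is at most~$3$ for all~$t$ outside a set of measure at most~$6\theta$.
\end{claim}

Call $y\notin\{a,b,c\}$ \emph{exceptional} for the side~$ab$ if $d_y(a,b)$ exceeds~$2\theta$ and differs from both $d_y(a,c)$ and~$d_y(c,b)$. Suppose that $y_1<y_2<y_3$ are exceptional. By the triangle inequality and symmetry we may assume that $d_{y_2}(c,b)>\theta$. Since $d_{y_3}(y_2,b)=d_{y_3}(a,b)>\theta$, we get $d_{y_2}(c,y_3)=d_{y_2}(c,b)>\theta$ from~\eqref{eq:strong}. Applying~\eqref{eq:strong} again gives $d_{y_3}(c,b)=d_{y_3}(y_2,b)=d_{y_3}(a,b)$, a contradiction. So each side has at most two exceptional points.

If the three paths share a vertex, then the cycle is zero. Otherwise, cancel the common segments at the three corners. A triangle remains. An interior vertex~$y$ of its side in~$[a,b]_t$ lies on neither of the other paths. With $m=\max\{d_y(a,c),d_y(c,b)\}$ we therefore have $m\leq t<d_y(a,b)\leq m+\theta$. Thus $y$ is exceptional, and $t$ lies in an interval of length~$\theta$ determined by~$y$. This proves the claim.

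\smallskip\noindent\emph{Step 2: cutting.}
Let $\mathcal K(s)$ be the simplicial complex of all finite $A\subset\bar P$ with $(a|b)_y\geq s$ for all $a,b\in A$ and $y\in\bar P\setminus\{a,b\}$. The edges of standard paths lie in~$\mathcal K(\rho/3)$.

Let $z$ be an integral $j$-cycle in~$\mathcal K(s)$ with $j\geq1$. We split~$z$, additively in norm, into simple loops if $j=1$, and into components under adjacency along facets if $j\geq2$. The $1$-skeleton of each piece stays connected when any one vertex is removed. By the four-point inequality, its vertices span a simplex of $\mathcal K(s-(j+1)|z|_1\delta_1)$. Coning off each piece from one of its vertices gives a filling of~$z$ of norm at most~$|z|_1$. If $|z|_1\leq j+2$, then $z$ is zero or the boundary of a simplex, and the filling is zero or that simplex.

Define an equivariant chain map $T_t\colon C_*(\bar P)\to C_*(\mathcal K(\rho/4))$ in degrees at most $n+1$ as follows. It fixes vertices and sends edges to standard paths. On orbit representatives of higher simplices~$\sigma$, let $T_t\sigma$ be the above filling of~$T_t\partial\sigma$. By Claim~\ref{claim:tri} and induction, $|T_t\sigma|_1$ is bounded in terms of~$n$ whenever $\dim\sigma\geq2$. Moreover, $|T_t\sigma|_1\leq1$ unless $t$ lies in the excluded set of a triangle of~$\sigma$. By averaging over~$I$, for every real chain~$\bar z$ of degree $2\leq k\leq n$ there is a $t\in I$ with
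\begin{equation}\label{eq:avg}
|T_t\bar z|_1\leq(1+C/\rho)\cdot|\bar z|_1.
\end{equation}

\noindent\emph{Step 3: lifting.}
By Theorem~\ref{thm:sc}(3), the map $\dot X\setminus P\to\bar X\setminus\bar P$ is a locally isometric covering. Loops of length less than~$\rho/20$ that stay $\rho/20$ away from~$\bar P$ lift to loops.

Let $A$ be a simplex of~$\mathcal K(\rho/4)$ with at least two vertices. A \emph{viewpoint} for~$A$ is a point $x\in\bar X$ with $(x|a)_y\geq\rho/8$ for all $a\in A$ and $y\in\bar P\setminus\{a\}$. The midpoint~$x$ of a geodesic between distinct $a,b\in A$ is a viewpoint. Indeed, given~$y$, we may assume that $y\neq a$. Then $(x|a)_y\geq\rho/4$, and so $(x|c)_y\geq\rho/4-\delta_1$ for all $c\in A\setminus\{y\}$.

Lift a viewpoint~$x$, and lift the geodesics~$[x,a]$ for $a\in A$ starting there. Their ends form a lift of~$A$ to~$P$. Its $\ncl w$-orbit is independent of all choices. To see this, let $x'$ be any viewpoint. Then $(x|x')_y\geq\rho/8-\delta_1$ for every $y\in\bar P$. Take a geodesic triangle $xx'a$ and cut off its corner at distance~$\rho/10$ from~$a$. By thinness, the remaining loop is subdivided into loops of length at most~$10\delta_1$ that stay $\rho/20$ away from~$\bar P$. So it lifts to a loop, and the two lifts of~$a$ agree.

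A viewpoint for~$A$ is also one for its faces. We thus obtain a chain map
\[ S\colon C_*(\mathcal K(\rho/4))_{\bar\Gamma}\to C_*(P)_\Gamma \]
of norm at most~$1$ such that $\pi S$ is induced by the inclusion.

\smallskip\noindent\emph{Step 4: conclusion.}
The Rips complex is contractible. So every real or integral homology class of~$\Gamma$ is represented by a cycle whose simplices $(1,g_1,\dots,g_k)$ have diameter at most~$100\delta$. Let $z$ be its image under $g\mapsto gv$. We claim that $ST_t\pi z=z$.

The vertices $v,g_1v,\dots,g_kv$ lie within $\rho+1$ of~$o$. Hence the standard paths between their images are single edges, and the image of~$o$ is a viewpoint. A path of length at most $\rho+2$ from~$o$ to~$g_iv$ projects to a path that is geodesic up to an additive error of~$2$. This projection fellow-travels a geodesic with a universal constant. By the argument of Step~3, the lift of the image of~$g_iv$ is~$g_iv$. This proves the claim.

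If $\bar z$ is homologous to~$\pi z$, then $ST_t\bar z$ is homologous to~$z$. The norm estimate now follows from~\eqref{eq:avg} and Proposition~\ref{prop:basic}(4).

Finally, $C_*(\bar P)$ is a free resolution, so $T_t$ induces the identity on $H_2(\bar\Gamma;\Z)$. Thus $ST_t$ embeds this group into $H_2(C_*(P)_\Gamma)$, compatibly with the maps from~$H_2(\Gamma;\Z)$. As $\langle w\rangle$ is malnormal, $C_k(P)$ is free for $k\geq1$. This gives an exact sequence
\[ 0=H_2(\langle w\rangle;\Z)\to H_2(\Gamma;\Z)\to H_2(C_*(P)_\Gamma)\to H_1(\langle w\rangle;\Z)\cong\Z. \]
So $H_2(\Gamma;\Z)\to H_2(\bar\Gamma;\Z)$ is injective, and its cokernel embeds into~$\Z$.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Choose an integer $\rho\geq C$ so large that the numbers $\rho_i=2^i\rho$ satisfy $\prod_i(1+C/\rho_i)^{-1}\geq1-\epsilon$. Enumerate all pairs $(x_i,y_i)$ of words in the generators of $\Gamma_0=\Gamma$.

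From a presentation of~$\Gamma_i$ we can compute a hyperbolicity constant and solve the word problem~\cite{Pap}. If $x_i$ and~$y_i$ commute in~$\Gamma_i$, put $\Gamma_{i+1}=\Gamma_i$. Otherwise, search for a $3^{-\rho_i}$-small word~$w_i$ that is conjugate to a word in $x_i$ and~$y_i$. The search ends by Lemma~\ref{lem:small}. Put $\Gamma_{i+1}=\Gamma_i/\ncl{w_i}$.

The colimit~$Q$ is recursively presented and torsion-free, and any two of its elements satisfy a non-trivial relation. Homology commutes with this colimit, and the semi-norm in~$Q$ is the infimum of the semi-norms in the~$\Gamma_i$. So Proposition~\ref{prop:step} gives the remaining assertions.
\end{proof}

\section{Mazes}\label{sec:mazes}

\begin{setup}\label{setup}
Let $K$ be as in Theorem~\ref{thm:D} and let $0<\epsilon<1/10$ be rational. Finitely many relations of~$K$ already define a perfect group. Its universal central extension~$\hK$ is finitely presented and superperfect. We have $K=\hK/L$, where $L$ is normally generated by a computable sequence of non-empty words $r_1,r_2,\dots$ in a finite generating set of~$\hK$. The five-term exact sequence gives $L/[L,\hK]\cong H_2(K;\Z)$, so $L=[L,\hK]$.
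\end{setup}

\subsection{Writing relators around holes}

A \emph{maze}~$\omega$ consists of an induced subgraph $X(\omega)$ of the square grid~$\Z^2$, a set of \emph{marked} vertices, and a labelling of the oriented edges. A label is a generator of~$\hK$, the inverse of one, or~$1$, and reversing an edge inverts its label. The marks will only be used to control torsion.

We view mazes as points of~$\mathcal A^{\Z^2}$ for a finite alphabet~$\mathcal A$. The letter at~$x$ records whether $x$ is a vertex, whether it is marked, and which labelled edges leave~$x$. We write $(\sigma^x\omega)(x')=\omega(x+x')$. A subshift is \emph{effectively closed} if it is defined by a recursively enumerable set of forbidden patterns.

\begin{prop}\label{prop:maze}
There is an effectively closed subshift~$\mathcal C$ of mazes that contains a non-empty maze, is closed under changing the marks, and has the following properties for all non-empty $\omega,\omega'\in\mathcal C$:
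\begin{enumerate}
\item The graph $X(\omega)$ is connected.
\item The labels of the closed paths at any vertex lie in~$L$ and normally generate~$L$.
\item The graphs $X(\omega)$ and $X(\omega')$ have a common vertex.
\item Some invariant mean on~$\Z^2$ gives $X(\omega)$ mass at least $1-\epsilon$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the maximum metric on the $(u,v)$-plane. Fix an integer~$q>0$ with $q^2\geq64/\epsilon$ and put
\[ b_1=10,\qquad s_n=(|r_n|+1)\,b_n,\qquad d_n=2^nq\,s_n,\qquad b_{n+1}=100\,d_n. \]
Let $\mathcal C$ consist of the mazes that satisfy the following conditions. Here $c$ is a large universal integer, and labels are read in the free group.
\begin{itemize}
\item[(M1)] Vertices at distance~$m$ are joined by a path of length at most~$cm$.
\item[(M2)] For every~$n$, within distance~$b_{n+1}$ of each vertex there is a closed path of length at most~$b_{n+1}$ with label~$r_n$.
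\item[(M3)] The boundary label of a bounded face of perimeter~$p$ is trivial or conjugate to some~$r_n^{\pm1}$ with $n\leq p$.
\item[(M4)] For every vertex~$x$ and every $m\geq1$, one of the half-planes $H=\{u\leq0\}$, $\{v\leq0\}$, $\{u+v\geq0\}$ is such that at most~$\epsilon m^2$ lattice points of $x+(H\cap[-m,m]^2)$ are non-vertices.
\end{itemize}
A violation can be detected effectively in a finite window. So $\mathcal C$ is an effectively closed subshift.

Conditions (M1)--(M3) give (1) and~(2), because the boundaries of the bounded faces normally generate the fundamental group of~$X(\omega)$. The half-boxes in~(M4) form a F\o lner sequence, which gives~(4). Two such half-boxes with fixed centres share at least $m^2/2-O(m)$ lattice points. This exceeds $2\epsilon m^2$ for large~$m$, which gives~(3).

It remains to find a non-empty maze. By compactness it suffices to satisfy (M1), (M3) and~(M4), together with (M2) for $n\leq n_0$, where $n_0$ is arbitrary.

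A \emph{gadget of level~$n$} is an integer translate of the following set. Take the triangle $\{u,v\geq0,\ u+v\leq s_n\}$ and its translate by $(0,s_n+d_n)$. Join them by vertical segments, called \emph{cuts}, on the lines $u=jb_n+\frac12$ for $1\leq j\leq|r_n|$. The diameter of the gadget is at most~$3d_n$.

For $n=n_0,\dots,1$ in turn, choose a maximal family of gadgets of level~$n$ at distance at least~$d_n$ from each other and from all gadgets chosen before. The vertices of our maze are the lattice points outside all triangles. An edge that crosses the $j$-th cut of a gadget of level~$n$ from left to right is labelled by the $j$-th letter of~$r_n$. Edges that cross no cut are labelled~$1$.

Unit squares have trivial label, and the face around a triangle of level~$n$ has label~$r_n^{\pm1}$. This gives~(M3). For~(M1), take a shortest grid path and replace each passage through a triangle by the shorter detour along the surrounding face. This multiplies the length by at most a universal factor.

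For~(M2), the ball of radius $b_{n+1}/3$ around a vertex meets at most one triangle and one cut of level greater than~$n$. One quadrant of the ball misses the triangle. So the ball contains an open square of side $b_{n+1}/6>16d_n$ that misses all gadgets of higher level. By maximality, a gadget of level~$n$ meets this square. The boundary of the face around its upper triangle is the required path.

For~(M4), the box $x+[-m,m]^2$ meets at most one triangle whose level satisfies $d_n>2m$. One of the three half-planes at~$x$ misses that triangle. For each~$n$ with $d_n\leq2m$, the box meets at most $(4m/d_n)^2$ triangles of level~$n$, each with at most~$4s_n^2$ lattice points. In total these contribute at most $64m^2\sum_n(s_n/d_n)^2\leq\epsilon m^2$ points.
\end{proof}

\subsection{Local rules}

We use the simulation theorem of Durand, Romashchenko and Shen \cite[Theorem~1]{DRS} and of Aubrun and Sablik~\cite{AS}: an effectively closed $\Z$-subshift, extended constantly in a second direction, is a letter-by-letter image of a $\Z^2$-subshift of finite type. As in the work of Barbieri and Sablik~\cite{BSa}, this lets one configuration of a subshift of finite type store a whole maze.

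\begin{lemma}\label{lem:col}
There are a subshift of finite type $\Sigma\subset\mathcal B^{\Z^2}$, a continuous shift-invariant map $\maze\colon\Sigma\to\mathcal C$, a \emph{display} map $\mathcal B\to\mathcal A$, and a relation of \emph{$e$-matching} on~$\mathcal B$ for each of the four unit vectors~$e$, such that:
\begin{enumerate}
\item Every letter of $c\in\Sigma$ displays $\maze(c)(0)$.
\item If $c$ $e$-matches $c'$ letter by letter, then $\maze(c')=\sigma^e\maze(c)$.
\item There are $c_\omega\in\Sigma$ with $\maze(c_\omega)=\omega$ such that $c_\omega$ $e$-matches $c_{\sigma^e\omega}$ letter by letter, for all $\omega\in\mathcal C$ and all~$e$.
\end{enumerate}
\end{lemma}
\begin{proof}
A sequence in $(\mathcal A\sqcup\{\#\})^\Z$ \emph{codes} $(a_i)\in\mathcal A^\N$ if there are nested residue classes~$J_i$ modulo~$3^i$ such that it equals~$\#$ on $J_{i+1}+3^i$ and equals~$a_i$ on $J_{i+1}+2\cdot3^i$. Such sequences form an effectively closed subshift. Every element of~$\mathcal A^\N$ has a code, and each~$a_i$ can be computed from a finite window of the code. Identify $\N$ with~$\Z^2$ computably.

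Consider the tuples $(t_0,(t_e)_e,a)$ in which $t_0$ codes some $\omega\in\mathcal C$, each $t_e$ codes~$\sigma^e\omega$, and $a$ is the constant sequence~$\omega(0)$. They form an effectively closed $\Z$-subshift. Let $\Sigma$ be given by the simulation theorem. A letter displays its $a$-entry, and $b$ $e$-matches~$b'$ if the $t_e$-entry of~$b$ equals the $t_0$-entry of~$b'$. For~(3), fix one code for each maze and use it in all tracks.
\end{proof}

\section{Presenting groups of locally constant functions}\label{sec:bool}

For a compact space~$Z$ and a group~$H$, let $C(Z,H)$ be the group of locally constant maps $Z\to H$. If $O\subset Z$ is clopen, then $f1_O$ denotes the map that equals~$f$ on~$O$ and is trivial elsewhere. The inductions in this section follow Baumslag's method for metabelian groups~\cite{Bau}.

\subsection{A solvable affine group}

Fix $\nu\geq4$, put $w_i=t_i^3-t_i$, and let
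\[ R=\Z[t_1,\dots,t_\nu][w_1^{-1},\dots,w_\nu^{-1}]. \]
The units $t_i$ and $t_i\pm1$ generate a free abelian group~$U$, and the~$w_i$ generate a subgroup $W\cong\Z^\nu$. The ring~$R$ is a free $\Z[W]$-module. A basis is the set~$\mathcal M$ of monomials of degree at most~$2$ in each variable.

Let $V$ be the free $R$-module with basis $p_1,p_2,p_3,s$. Let $\Lambda$ be the group of affine maps of~$V$ whose linear part has the form
\[ p_j\mapsto u_jp_j+a_js,\qquad s\mapsto ws\qquad(u_j\in U,\ a_j\in R,\ w\in W). \]
It has a normal series with factors $V$, $R^3$ and $U^3\times W$. So it is torsion-free and solvable.

\begin{lemma}\label{lem:Lambda}
The group~$\Lambda$ is finitely presented.
\end{lemma}
\begin{proof}
We first present $R\rtimes U$. Adjoin to~$U$ a generator~$a$, and write $a^u$ for its conjugate by~$u$. Impose $a^{t_i+1}=a^{t_i}\cdot a$ and $a^{t_i-1}=a^{t_i}\cdot a^{-1}$. Also require the~$a^m$ to commute for all monomials~$m$ of degree at most~$1$ in each variable.

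Suppose that the~$a^m$ commute for multidegrees up to $(n_1,\dots,n_\nu)\geq(1,\dots,1)$. When $n_i$ is raised by one, the only pairs not covered directly or by conjugation with~$t_i$ are $m,t_im'$, where $m$ and~$m'$ have $t_i$-degrees $0$ and~$n_i$. Conjugating $[a^m,a^{m'}]=1$ by $t_i+1$ shows that $a^{t_im}a^m$ commutes with $a^{t_im'}a^{m'}$. Three of the four pairs of factors are known to commute, so $a^m$ commutes with~$a^{t_im'}$. By induction, all~$a^m$ commute. The group that they generate is mapped into itself by $t_i$ and~$t_i\pm1$. Hence the normal closure of~$a$ is abelian, and the linear relations identify it with~$R$.

Let $\tau_j(a)$ be the translation by~$ap_j$, let $\xi_j(r)$ be the transvection $p_j\mapsto p_j+rs$, and let $U_j\cong U$ scale~$p_j$. Both $\langle\tau_j(R),U_j\rangle$ and $B_j=\langle\xi_j(R),U_j\rangle$ are isomorphic to $R\rtimes U$. Let $H_j$ be their amalgam over~$U_j$. Let $w\in W$ act on~$H_j$ by fixing~$B_j$ and sending $\tau_j(a)$ to~$\tau_j(wa)$. Define a finitely presented quotient~$\Lambda'$ of $(H_1\times H_2\times H_3)\rtimes W$ by requiring
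\[ \tau_0(b)=\xi_j(1)\,\tau_j(b)\,\xi_j(1)^{-1}\tau_j(b)^{-1} \]
to be independent of~$j$ for all $b\in\mathcal M$.

By conjugation, the same holds for all $b$ in the $\Z$-basis $W\mathcal M$ of~$R$. So these elements commute with every~$H_j$, and $\tau_0$ extends additively to~$R$. We claim that
\[ \xi_j(r)\,\tau_j(a)\,\xi_j(r)^{-1}=\tau_0(ra)\,\tau_j(a)\qquad\text{for all $r,a\in R$.} \]
For $r=1$ this follows from additivity in~$a$. Conjugation by~$U_j$ gives it for $r\in U$, and $U$ generates~$R$ additively. Thus all relations of $\Lambda=V\rtimes(B_1\times B_2\times B_3\times W)$ hold in~$\Lambda'$, where $W$ consists of the scalar maps. So the natural map $\Lambda'\to\Lambda$ is an isomorphism.
\end{proof}

Write $W=\Z^2\times\Z^{\nu-2}$. The action on~$s$ gives a homomorphism $\Lambda\to W\to\Z^2$, which we denote by $\lambda\mapsto\bar\lambda$. Let $\Lambda_1$ be its kernel. Using scalar maps we get $\Lambda=\Lambda_1\rtimes\Z^2$.

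\subsection{Commutation from finitely many relations}

Let $\bar V=V/3V$, and let $Y$ be the compact space of affine maps $\bar V\to\F_3$. The group~$\Lambda$ acts on~$\bar V$, and hence on $Y$ and on~$C(Y,\hK)$.

For an affine subspace $A\subset\bar V$, let $C_A\leq C(Y,\hK)$ consist of the functions that depend only on~$y|_A$. For a point~$v$ we have $C_v\cong\hK^3$. Since $\hK$ is perfect and $[k1_O,k'1_{O'}]=[k,k']1_{O\cap O'}$, the group~$C_A$ is generated by the~$C_v$ with $v$ in any set that affinely spans~$A$.

\begin{prop}\label{prop:bool}
The group $C(Y,\hK)\rtimes\Lambda_1$ is obtained from $C_0*\Lambda_1$ by imposing finitely many relations.
\end{prop}
\begin{proof}
The stabiliser of $0\in\bar V$ in~$\Lambda_1$ is $3V\rtimes(B_1\times B_2\times B_3\times\Z^{\nu-2})$, which is finitely generated. Making it commute with~$C_0$ yields $(*_{v\in\bar V}C_v)\rtimes\Lambda_1$.

For $n\in\N^\nu$, let $P_n\subset\bar V$ consist of the sums $\sum_ja_jp_j$ in which the~$a_j$ are polynomials of multidegree at most~$n$. The group $C_{P_{(2,\dots,2)}}$ is a finite power of~$\hK$. Impose its finitely many relations, and call the resulting group~$H$.

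Call an affine subspace~$A$ \emph{good} if the maps $C_v\to H$ for $v\in A$ extend to a homomorphism $C_A\to H$. Such an extension is unique. Goodness is invariant under~$\Lambda_1$, in particular under translations, and it passes to subspaces and directed unions. It suffices to show that $\bar V$ is good.

\begin{claim}\label{claim:four}
Let $A=A_0\oplus\dots\oplus A_4$ be a linear subspace. If $A^i=\bigoplus_{j\neq i}A_j$ is good for $i=1,\dots,4$, then $A$ is good.
\end{claim}

We may assume that $A$ is finite. Let $E$ consist of $0$ and bases of the~$A_j$. Then $C_A$ is the group of all maps $\F_3^E\to\hK$. Any three points of~$E$ lie in some~$A^i$, so they span a good subspace.

Let $J\leq H$ be the perfect group generated by the images of the~$C_e$ with $e\in E$. For $e\in E$ and $c\in\F_3$, let $J_{e,c}$ be generated by the images of the functions that are supported in $\{y(e)=c\}$ and depend only on $y(e)$ and one further coordinate~$y(e')$. For fixed~$e$, these three groups generate~$J$. They commute with each other because triples span good subspaces.

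As $J$ is perfect, its quotient~$\bar J$ by the centre has trivial centre. So $\bar J=\prod_c\bar J_{e,c}$ for each~$e$. Every direct factor~$D$ of~$\bar J$ satisfies $D=[D,\bar J]=\prod_c(D\cap\bar J_{e,c})$. Refining repeatedly, we find
\[ \bar J=\prod_{y\in\F_3^E}\bar J_y,\qquad\text{where }\bar J_y=\bigcap_{e\in E}\bar J_{e,y(e)}. \]
The image in~$\bar J$ of a constant function $k\in C_e$ does not depend on~$e$. Let $\psi_y(k)$ be its component in~$\bar J_y$. Then $f\mapsto(\psi_y(f(y)))_y$ is a homomorphism $C_A\to\bar J$ that extends the given maps on all~$C_e$. Since $C_A$ is superperfect, it lifts to a homomorphism $\psi\colon C_A\to J$. Lifts of maps from perfect groups through central extensions are unique. So $\psi$ is the given map on each~$C_e$, and hence on each~$C_{A^i}$.

Now let $v=v_0+\dots+v_4\in A$. The subspace $v+A_1+A_2$ is good. It contains the points $v-v_1$, $v-v_2$ and $v-v_1-v_2$ of $A^1\cup A^2$, whose affine span contains~$v$. Thus $\psi$ is the given map on~$C_v$ too. This proves the claim.

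Suppose that $n_i\geq3$, and let $n'$ be obtained from~$n$ by lowering~$n_i$ by one. For elements of~$P_n$, the values at $t_i=0,1,-1$ and the coefficient of~$t_i^{n_i}$ can be prescribed independently. The kernels of these four maps are the spaces $(t_i-c)P_{n'}$ with $c\in\F_3$ and the space~$P_{n'}$. So they are the spaces~$A^i$ of a decomposition of~$P_n$ as in Claim~\ref{claim:four}. They are all $\Lambda_1$-images of~$P_{n'}$. By induction, every~$P_n$ is good.

Put $\bar R=R/3R$. Every finite subset of $P_\infty=\bar Rp_1\oplus\bar Rp_2\oplus\bar Rp_3$ lies in some~$uP_n$ with $u\in U$. Hence $P_\infty$ is good. Finally, consider
\[ \bar V=\bar Rp_1\oplus\bar Rp_2\oplus\bar Rp_3\oplus\bar R\,(s+p_1+p_2+p_3). \]
The sum of any three summands is $P_\infty$ or some~$\xi_j(1)P_\infty$. By Claim~\ref{claim:four}, $\bar V$ is good.
\end{proof}

\section{The embedding: Proof of Theorem~\ref{thm:D}}\label{sec:emb}

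\subsection{Construction}

Choose~$\nu$ so large that the alphabet~$\mathcal B$ of Lemma~\ref{lem:col} can be identified with a subset of~$\F_3^{\mathcal M}$. Extend the configurations of~$\Sigma$ constantly in the extra directions, so that $\Sigma$ is a subshift of finite type over~$\Z^{\nu-2}$. A point $y\in Y$ determines a configuration
\[ \eta_y\colon W\to\F_3^{\mathcal M},\qquad\eta_y(w)=\bigl(y(wbs)-y(0)\bigr)_{b\in\mathcal M}. \]
Every configuration arises in this way, and $\Lambda$ acts on configurations by translation through its image in~$W$. The \emph{column} of~$y$ over $x\in\Z^2$ is $\eta_y(x,\cdot)$.

We say that $y$ \emph{shows} an edge from~$x$ to $x+e$ with label~$a$ if $\eta_y(x,0)$ displays such an edge and $\eta_y(x+e,0)$ displays its reverse. This is a clopen condition. We say that $x$ is \emph{sound} for~$y$ if the following hold:
\begin{itemize}
\item The column over~$x$ lies in~$\Sigma$ and displays a vertex.
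\item For each edge that it displays, in direction~$e$ say, it $e$-matches the column over $x+e$, and all letters of the latter display the reverse edge.
\end{itemize}
These are local conditions. So the set of~$y$ for which $0$ is unsound is the union of the $\Z^{\nu-2}$-translates of a clopen set~$D$.

Let $Z_x\subset Y$ be the closed set of all~$y$ such that every point reachable from~$x$ along shown edges, including $x$ itself, is sound. Let $y\in Z_x$. By Lemma~\ref{lem:col} and Proposition~\ref{prop:maze}(1), the reachable points and edges form a maze $\omega_y\in\mathcal C$, and the column over each of its vertices~$x'$ stores~$\sigma^{x'}\omega_y$.

The maze~$\omega_y$ does not depend on~$x$, because any two candidates share a vertex by Proposition~\ref{prop:maze}(3). Hence
\[ Z_x\cap Z_{x'}=\{y\in Z_x\mid x'\in X(\omega_y)\}, \]
and this set is clopen in~$Z_x$. By Lemma~\ref{lem:col}(3), every non-empty maze in~$\mathcal C$ is of the form~$\omega_y$.

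\begin{defn}
Let $N$ be the group of all maps $f\colon\{(y,x)\mid x\in\Z^2,\ y\in Z_x\}\to K$ such that
\begin{itemize}
\item each $f(\cdot,x)$ is locally constant,
\item $f(y,x')=a^{-1}f(y,x)\,a$ for each edge of~$\omega_y$ from $x$ to~$x'$ with label~$a$, and
\item $f(y,\cdot)$ is trivial for all~$y$ outside some finite union of sets~$Z_x$.
\end{itemize}
The group~$\Lambda$ acts on~$N$ by $(\lambda f)(\lambda y,x+\bar\lambda)=f(y,x)$. We put $G=N\rtimes\Lambda$.
\end{defn}

Let $N_x\leq N$ consist of the maps supported over~$Z_x$. Closed paths have trivial label in~$K$, so $f\mapsto f(\cdot,x)$ is an isomorphism $N_x\cong C(Z_x,K)$. Enumerating $\Z^2$ as $x_1,x_2,\dots$ gives
\begin{equation}\label{eq:sum}
N\cong\bigoplus_i C\bigl(Z_{x_i}\setminus(Z_{x_1}\cup\dots\cup Z_{x_{i-1}}),\,K\bigr).
\end{equation}
In particular, $N$ is a directed union of finite direct powers of~$K$.

\subsection{Finite presentation}

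\begin{prop}\label{prop:fp}
The group~$G$ is finitely presented.
\end{prop}
\begin{proof}
The amalgam $(C(Y,\hK)\rtimes\Lambda_1)*_{\Lambda_1}\Lambda$ is finitely presented, by Lemma~\ref{lem:Lambda} and Proposition~\ref{prop:bool}. For $x\in\Z^2\leq\Lambda$ and $f\in C(Y,\hK)$, put $\phi_x(f)=x\,(x^{-1}\cdot f)\,x^{-1}$, where the dot denotes the action. Then $\lambda\phi_x(f)\lambda^{-1}=\phi_{x+\bar\lambda}(\lambda\cdot f)$ for all $\lambda\in\Lambda$.

Let $D_{e,a}$ be the set of~$y$ that show an edge from $0$ to~$e$ with label~$a$. Define~$G'$ by imposing on the amalgam the finitely many relations
\[ \phi_0(k1_D)=1,\qquad\phi_0(g1_{D_{e,a}})=\phi_e\bigl((a^{-1}ga)1_{D_{e,a}}\bigr). \]
Here $k$ and~$g$ range over finite generating sets of $\hK$ and~$C_0$.

The elements~$k1_D$ normally generate $C(D,\hK)$. The $V$-translates of~$C_0$ generate $C(Y,\hK)$, and $V$ preserves~$D_{e,a}$. So conjugation and compactness give the following in~$G'$:
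\begin{itemize}
\item[(a)] If $x$ is unsound for all~$y$ in the support of~$f$, then $\phi_x(f)=1$.
\item[(b)] If all~$y$ in the support of~$f$ show a given path from~$x$ to~$x'$ with label~$h$, then $\phi_x(f)=\phi_{x'}(h^{-1}fh)$.
\end{itemize}

Send $\phi_x(f)$ to the image of~$f$ in $C(Z_x,K)\cong N_x$. This defines a homomorphism $G'\to G$ that is the identity on~$\Lambda$. Indeed, $D$ misses~$Z_0$, and a point of~$D_{e,a}$ lies in~$Z_0$ if and only if it lies in~$Z_e$. We construct an inverse.

First, $\phi_x$ factors through~$N_x$. For $y\in Y$, let $L_y$ be the set of $k\in\hK$ such that $\phi_x(k1_O)=1$ for all clopen subsets~$O$ of some neighbourhood of~$y$. This is a normal subgroup of~$\hK$. If $y\notin Z_x$, then $y$ shows a path from~$x$ to an unsound point. The same holds near~$y$, so $L_y=\hK$ by (a) and~(b). If $y\in Z_x$, then (b) shows that the label of every closed path of~$\omega_y$ at~$x$ is central in~$\hK/L_y$. By Proposition~\ref{prop:maze}(2) and Setup~\ref{setup}, we get $L_y\supset[L,\hK]=L$. By compactness, $\phi_x$ kills every~$f$ with $f(Z_x)\subset L$, as required.

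We now regard the~$\phi_x$ as maps $N_x\to G'$. By~(b) and compactness, $\phi_x$ and~$\phi_{x'}$ agree on $N_x\cap N_{x'}$.

Let $f\in N_x$ and $f'\in N_{x'}$ have disjoint supports in~$Y$. By Proposition~\ref{prop:maze}(3), any $y\in Z_x$ and $y'\in Z_{x'}$ lie in a common~$Z_{x''}$. The same then holds for neighbourhoods of these points in $Z_x$ and~$Z_{x'}$. So we can cut $f$ and~$f'$ into finitely many pieces such that each piece of~$f$ and each piece of~$f'$ lie in a common~$N_{x''}$, where they commute. Hence $\phi_x(f)$ commutes with~$\phi_{x'}(f')$.

By~\eqref{eq:sum}, the~$\phi_x$ therefore combine to a $\Lambda$-equivariant homomorphism $N\to G'$. It induces the inverse $G\to G'$.
\end{proof}

\subsection{Extending bounded classes}

Let $O_x=\{y\in Z_x\mid x\text{ is marked in }\omega_y\}$. We embed~$K$ into~$N_0$ by $k\mapsto k1_{O_0}$.

\begin{prop}\label{prop:ext}
Let $A\leq K$ be a central subgroup and let $G_A=G/\ncl A$.
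\begin{enumerate}
\item For $k\geq1$, every $\beta\in H^k_b(K/A;\R)$ is the restriction of a class on~$G_A$ of norm at most $\|\beta\|_\infty/(1-\epsilon)$.
\item Every homogeneous quasimorphism on~$K$ extends to one on~$G$.
\item If $K$ and $K/A$ are torsion-free, then so is~$G_A$.
\end{enumerate}
\end{prop}
\begin{proof}
The normal closure~$\ncl A$ consists of the finite products $\prod_xa_x1_{O_x}$ with $a_x\in A$. It is central in~$N$.

Choose $y\in Z_0$ such that all vertices of~$\omega_y$ are marked. For $\lambda\in\Lambda$, define a homomorphism $\ev_\lambda\colon N\to K$ by $\ev_\lambda(f)=(\lambda f)(y,0)$. It maps~$\ncl A$ into~$A$. Its restriction to~$K$ is an inner automorphism if $\bar\lambda\in X(\omega_y)$, and is trivial otherwise. Combine an invariant mean on the solvable group~$\Lambda_1$ with the mean of Proposition~\ref{prop:maze}(4). This gives a right-invariant mean~$\mathfrak m$ on~$\Lambda$ for which $\{\lambda\mid\bar\lambda\in X(\omega_y)\}$ has mass $\mu\geq1-\epsilon$.

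\emph{Ad~1.} Let $c$ be an invariant bounded homogeneous cocycle representing~$\beta$. Put
\[ \tilde c(f_0\lambda_0,\dots,f_k\lambda_k)=\mathfrak m\bigl(\lambda\mapsto c(\ev_\lambda f_0,\dots,\ev_\lambda f_k)\bigr). \]
This is a cocycle on~$G_A$ with $\|\tilde c\|_\infty\leq\|c\|_\infty$. It is invariant under~$N$ because the $\ev_\lambda$ are homomorphisms, and under~$\Lambda$ because $\mathfrak m$ is right-invariant.

By the prism formula, the pullback of~$c$ by an inner automorphism differs from~$c$ by the coboundary of an invariant cochain of norm at most~$k\|c\|_\infty$. The pullback by the trivial map is a constant cocycle, and so it is the coboundary of a constant. These primitives are uniformly bounded, so they can be averaged. Hence $[\tilde c]$ restricts to~$\mu\beta$, and we divide by~$\mu$.

\emph{Ad~2.} A homogeneous quasimorphism~$\varphi$ on~$K$ is constant on conjugacy classes. The values of any $f\in N$ lie in finitely many conjugacy classes. So $\Phi(f\lambda')=\mathfrak m(\lambda\mapsto\varphi(\ev_\lambda f))$ is defined. On~$N$ it is a $\Lambda$-invariant quasimorphism, and hence it is a quasimorphism on~$G$. Its homogenisation restricts to~$\mu\varphi$ on~$K$.

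\emph{Ad~3.} It suffices to show that $N/\ncl A$ is torsion-free. Suppose that $f^m=\prod_xa_x1_{O_x}$ with $m\geq1$. For each~$x$, choose $y_x\in Z_x$ such that $x$ is the only marked vertex of its maze. Then $b_x=f(y_x,x)$ satisfies $b_x^m=a_x$. So $b_x\in A$, and $b_x=1$ for almost all~$x$. The element $f\cdot\prod_xb_x^{-1}1_{O_x}$ has finite order in the torsion-free group~$N$. Thus $f\in\ncl A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Combine~\eqref{eq:sum}, Proposition~\ref{prop:fp}, and Proposition~\ref{prop:ext} for $A=1$, after decreasing~$\epsilon$.
\end{proof}

\section{From groups to manifolds}\label{sec:mfd}

\subsection{The groups: Proof of Theorem~\ref{thm:B}}\label{subsec:B}

Take a $C'(1/6)$ presentation with two generators and three relators, none a proper power, whose exponent sums are $(1,0)$, $(0,1)$ and~$(0,0)$. Let $\Gamma$ be the free product of this group with the fundamental group of a hyperbolic integral homology $3$-sphere. Then $\Gamma$ is torsion-free, hyperbolic and perfect, and $H_2(\Gamma;\Z)\cong H_3(\Gamma;\Z)\cong\Z$. The generators $\alpha_2$ and~$\alpha_3$ of these groups have positive $l^1$-semi-norm, because all real cohomology classes of degree at least~$2$ of a hyperbolic group are bounded~\cite{Min}.

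Let $Q$ be given by Theorem~\ref{thm:C} for $n=3$ and $\epsilon=1/2$. Let $\widetilde\Gamma$ and~$K$ be the universal central extensions of $\Gamma$ and~$Q$. If $L'$ is the kernel of $\widetilde\Gamma\to Q$, then $K\cong\widetilde\Gamma/[L',\widetilde\Gamma]$ by the five-term exact sequence. So $K$ is finitely generated, recursively presented and superperfect. It has no free subgroups, and it is torsion-free because $Q$ and $H_2(Q;\Z)$ are. Let $G$ be the group constructed from~$K$ in Section~\ref{sec:emb}.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Theorem~\ref{thm:D}, the group~$G$ is finitely presented and torsion-free and has no free subgroups.

The image of~$\alpha_2$ in~$Q$ has positive semi-norm. So $H^2_b(K;\R)\cong H^2_b(Q;\R)\neq0$ by Proposition~\ref{prop:basic}. Since $H^2(K;\R)=0$, there are a homogeneous quasimorphism~$\varphi$ on~$K$ and an element $g\in K$ with $\varphi(g)\neq0$. By Theorem~\ref{thm:D}, $\varphi$ extends to~$G$. As $K$ is perfect, we have $g\in[G,G]$, and Bavard duality~\cite{Bav} gives $\scl_Gg>0$.
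\end{proof}

\subsection{The manifolds: Proof of Theorem~\ref{thm:A}}\label{subsec:A}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $A\cong\Z$ be the image of $H_2(\Gamma;\Z)$ in $H_2(Q;\Z)=\ker(K\to Q)$. By Theorem~\ref{thm:C}, the group $K/A$ is torsion-free. So $G_A$ is finitely presented and torsion-free, by Proposition~\ref{prop:ext}(3), and it has no free subgroups.

The map $\widetilde\Gamma\to K$ induces a lift $\Gamma\to K/A$ of $\Gamma\to Q$. By Proposition~\ref{prop:basic}(1) and Proposition~\ref{prop:ext}(1), the images $\beta_2,\beta_3\in H_*(G_A;\R)$ of $\alpha_2,\alpha_3$ are integral classes of positive semi-norm.

Let $G_m=(G_A)^m\rtimes\Z$, where $\Z$ permutes the factors cyclically. Let $\gamma_m\in H_2(G_m;\R)$ be the class~$\beta_2$ in the first factor. The factors are conjugate and $\Gamma$ is perfect, so the K\"unneth formula shows that the diagonal map sends~$\beta_2$ to~$m\gamma_m$. Thus $\|\gamma_m\|_1\leq\|\beta_2\|_1/m$. Conversely, the transfer to $(G_A)^m\times m\Z$ has norm at most~$m$. Followed by the projection to the first factor, it sends~$\gamma_m$ to~$\beta_2$. Hence $\|\gamma_m\|_1=\|\beta_2\|_1/m$.

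Let $d\geq4$ and write $d-2=2a+3b$ with integers $a,b\geq0$. Consider the integral class
\[ \zeta_m=\gamma_m\times\beta_2^{\times a}\times\beta_3^{\times b}\in H_d\bigl(G_m\times(G_A)^{a+b};\R\bigr). \]
By Proposition~\ref{prop:basic}(3), the numbers $\|\zeta_m\|_1$ are positive and tend to zero. The group $G_m\times(G_A)^{a+b}$ is finitely presented and torsion-free and has no free subgroups. For each integer $j\geq1$, Theorem~\ref{thm:thom} applied to~$j\zeta_m$ yields a $d$-manifold with this fundamental group and with simplicial volume $j\cdot c_d\cdot\|\zeta_m\|_1$. These numbers are positive and dense in~$\R_{\geq0}$.
\end{proof}

\subsection{Related problems}

Our manifolds come from surgery, and we have no control over their higher homotopy groups. We do not know whether the manifolds in Theorem~\ref{thm:A} can be chosen aspherical, or whether the group in Theorem~\ref{thm:B} can have a finite classifying space. By Calegari's theorem~\cite{Cal10}, that group cannot satisfy a law.

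{\small
\begin{thebibliography}{99}
\bibitem{AS} N.~Aubrun, M.~Sablik. Simulation of effective subshifts by two-dimensional subshifts of finite type. \emph{Acta Appl.\ Math.}~126, 2013.
\bibitem{BSa} S.~Barbieri, M.~Sablik. A generalization of the simulation theorem for semidirect products. \emph{Ergodic Theory Dynam.\ Systems}~39, 2019.
\bibitem{Bau} G.~Baumslag. Subgroups of finitely presented metabelian groups. \emph{J.~Austral.\ Math.\ Soc.}~16, 1973.
\bibitem{Bav} C.~Bavard. Longueur stable des commutateurs. \emph{Enseign.\ Math.}~37, 1991.
\bibitem{BBFS} M.~Bestvina, K.~Bromberg, K.~Fujiwara, A.~Sisto. Acylindrical actions on projection complexes. \emph{Enseign.\ Math.}~65, 2019. arXiv:1711.08722.
\bibitem{BH} M.~Bridson, A.~Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.
\bibitem{Cal07} D.~Calegari. Stable commutator length in subgroups of $\mathrm{PL}^+(I)$. \emph{Pacific J.~Math.}~232, 2007.
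\bibitem{Cal10} D.~Calegari. Quasimorphisms and laws. \emph{Algebr.\ Geom.\ Topol.}~10, 2010.
\bibitem{Co14} R.~Coulon. On the geometry of Burnside quotients of torsion free hyperbolic groups. \emph{Internat.\ J.~Algebra Comput.}~24, 2014.
\bibitem{Co16} R.~Coulon. Partial periodic quotients of groups acting on a hyperbolic space. \emph{Ann.\ Inst.\ Fourier}~66, 2016.
\bibitem{CFH} R.~Coulon, F.~Fournier-Facio, M.-C.~Ho. First-order theory of torsion-free Tarski monsters. arXiv:2508.21244.
\bibitem{CSW} R.~Coulon, A.~Sisto, H.~Wilton. Power quotients of surface groups and mapping class groups. arXiv:2507.13701.
\bibitem{CL} D.~Crowley, C.~L\"oh. Functorial seminorms on singular homology and (in)flexible manifolds. \emph{Algebr.\ Geom.\ Topol.}~15, 2015.
\bibitem{DG} T.~Delzant, M.~Gromov. Courbure m\'esoscopique et th\'eorie de la toute petite simplification. \emph{J.~Topol.}~1, 2008.
\bibitem{DRS} B.~Durand, A.~Romashchenko, A.~Shen. Effective closed subshifts in 1D can be implemented in 2D. In \emph{Fields of logic and computation}, Springer, 2010. arXiv:1003.3103.
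\bibitem{FL} F.~Fournier-Facio, Y.~Lodha. Second bounded cohomology of groups acting on $1$-manifolds and applications to spectrum problems. \emph{Adv.\ Math.}~428, 2023.
\bibitem{Fri} R.~Frigerio. \emph{Bounded cohomology of discrete groups}. AMS, 2017.
\bibitem{Gro} M.~Gromov. Volume and bounded cohomology. \emph{Publ.\ Math.\ IH\'ES}~56, 1982.
\bibitem{HL} N.~Heuer, C.~L\"oh. The spectrum of simplicial volume. \emph{Invent.\ Math.}~223, 2021. arXiv:1904.04539.
\bibitem{Hig} G.~Higman. Subgroups of finitely presented groups. \emph{Proc.\ Roy.\ Soc.\ London Ser.~A}~262, 1961.
\bibitem{Kap} I.~Kapovich. A non-quasiconvexity embedding theorem for hyperbolic groups. \emph{Math.\ Proc.\ Cambridge Philos.\ Soc.}~127, 1999.
\bibitem{LS} J.-F.~Lafont, B.~Schmidt. Simplicial volume of closed locally symmetric spaces of non-compact type. \emph{Acta Math.}~197, 2006.
\bibitem{LM} Y.~Lodha, J.~T.~Moore. A nonamenable finitely presented group of piecewise projective homeomorphisms. \emph{Groups Geom.\ Dyn.}~10, 2016.
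\bibitem{Min} I.~Mineyev. Straightening and bounded cohomology of hyperbolic groups. \emph{Geom.\ Funct.\ Anal.}~11, 2001.
\bibitem{Mon} N.~Monod. Lamplighters and the bounded cohomology of Thompson's group. \emph{Geom.\ Funct.\ Anal.}~32, 2022.
\bibitem{Ol80} A.~Yu.~Ol'shanskii. On the question of the existence of an invariant mean on a group. \emph{Uspekhi Mat.\ Nauk}~35, 1980.
\bibitem{Ol93} A.~Yu.~Ol'shanskii. On residualing homomorphisms and $G$-subgroups of hyperbolic groups. \emph{Internat.\ J.~Algebra Comput.}~3, 1993.
\bibitem{OS} A.~Yu.~Ol'shanskii, M.~V.~Sapir. Non-amenable finitely presented torsion-by-cyclic groups. \emph{Publ.\ Math.\ IH\'ES}~96, 2002.
\bibitem{Pap} P.~Papasoglu. An algorithm detecting hyperbolic groups. In \emph{Geometric and computational perspectives on infinite groups}, AMS, 1996.
\bibitem{Som} T.~Soma. The Gromov invariant of links. \emph{Invent.\ Math.}~64, 1981.
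\bibitem{Tho} R.~Thom. Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables. \emph{Comment.\ Math.\ Helv.}~28, 1954.
\end{thebibliography}}

\end{document}
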